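# Finite Models for Group Actions on $p$-Complete Spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which coherent actions of a finite group $G$ on finite $p$-complete spectra are built from finitely many orbits. An object of $\mathrm{Fun}(BG,\mathrm{Perf}(\mathbb S_p))$ lies in the thick subcategory generated by the permutation modules if and only if its restriction to every cyclic $p$-subgroup does. On a cyclic group, the only obstructions are fixed point dimensions with values in $\mathbb Z_p/\mathbb Z$. This identifies the image of the functor whose full faithfulness is the Segal conjecture. As an application, we show that a derived equivalence of blocks which is defined over the sphere is splendid, provided that one of the blocks is principal or has a normal defect group.

## 1 Introduction

Fix a prime $p$ and a finite group $G$. For a commutative ring spectrum $R$, Treumann [Tre15] proposed to study $\mathrm{Fun}(BG,\mathrm{Perf}(R))$ as a form of modular representation theory. An object of this category is specified by infinitely many coherence data, and to work with it one wants a finite model. Nadig's comparison of Takai and Treumann dualities [Nad24], for instance, rests on recognising a bimodule over $KU_p$ as the $K$-theory of a matrix algebra. Treumann and Mathew [Tre15] raised the question of which representations can be built from permutation modules. We answer it for the $p$-complete sphere $\mathbb S_p$.

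Write $\mathrm{Rep}(G)=\mathrm{Fun}(BG,\mathrm{Perf}(\mathbb S_p))$. We call a representation *finite* if it lies in the thick subcategory generated by the permutation modules $\mathbb S_p[G/K]$. Maps between finite representations are described by Carlsson's theorem [Car84], which builds on work of Lin, Gunawardena and Adams–Gunawardena–Miller [AGM85]:

**Theorem 1.1 (Segal Conjecture).** *For a finite $p$-group $P$, the compact $\mathbb S_p$-modules in genuine $P$-spectra are Borel complete. They therefore embed fully faithfully in $\mathrm{Rep}(P)$, as the finite representations.*

This does not say how to recognise a finite representation. An example suggests the answer. Representation spheres interpolate $p$-adically, so there are actions on $\mathbb S_p$ whose fixed points under a subgroup $Q$ have a "dimension" $f(Q)\in\mathbb Z_p$. Such an action cannot be finite unless all the $f(Q)$ are integers. For $P=C_p\times C_p$, Borel's formula reads
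$$p\,f(P)=\sum_{|Q|=p}f(Q)-f(1).$$
So if $f$ is integral on cyclic subgroups, then $f(P)\in\mathbb Z_p\cap\frac1p\mathbb Z=\mathbb Z$. Our main result shows that this pattern holds for all groups and all representations.

**Theorem 1.2 (Cyclic Detection).** *A representation $U\in\mathrm{Rep}(G)$ is finite if and only if its restriction to every cyclic $p$-subgroup is finite. No smaller family of subgroups has this property.*

For cyclic groups we give a complete set of obstructions in $\mathbb Z_p/\mathbb Z$, which we call weights (Theorem 4.1). It follows that, for a $p$-group, compact genuine $\mathbb S_p$-modules satisfy descent from the cyclic subgroups (Corollary 4.3).

For actions on *spaces*, Dwyer and Wilkerson [DW88, DW91] recover the fixed points from localized Borel cohomology and its Steenrod operations. Their method uses the instability condition, which is not available for spectra. For actions on spheres, a classification by dimension functions was announced by Grodal and Smith [GS]. Subramanian [Sub26] has recently extended the Segal conjecture in another direction, to large coefficient spectra. We know of no earlier result of the form of Theorem 1.2 beyond the case of spheres.

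In Section 2 we recall Carlsson's filtration, which reduces the problem to localized Borel cohomology. Section 3 contains the main new argument. We treat localized cohomology as a flat bundle on the complement of the rational hyperplanes, and prove that it is an iterated extension of trivial bundles if its local monodromy is controlled. This is modelled on the triviality of stratified bundles on projective space [Gie75]. We prove Theorem 1.2 in Section 4.

In Section 5 we turn to bimodules. Treumann asked how equivalences of blocks over ring spectra compare with classical ones. Feng, Treumann and Yuan [FTY23] formulated Broué's abelian defect group conjecture over ring spectra. They proved it for cyclic defect groups and showed that it implies the original conjecture. Let $k$ be a finite field of characteristic $p$ and let $\Lambda=\mathbb S_{W(k)}$ be its spherical Witt vectors. We prove the following (Theorem 5.4).

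**Theorem 1.3.** *Let $b$ and $c$ be blocks of $kG$ and $kH$, where $c$ is principal or has a normal defect group. If $M$ is an invertible $(\Lambda[G]b,\Lambda[H]c)$-bimodule over $\Lambda$, then $k\otimes_\Lambda M$ is isomorphic in the derived category to a splendid Rickard complex.*

In particular, the $\Lambda$-linear form of Broué's conjecture for a block implies Rickard's splendid form [Ric96] for that block.

## 2 Representations over the Sphere

Homology and cohomology have coefficients in $\mathbb F_p$, and $\mathcal A$ is the Steenrod algebra. Until Section 5, tensor products and duals are taken over $\mathbb S_p$. The letter $P$ denotes a finite $p$-group and $E$ an elementary abelian $p$-group. Genuine $P$-spectra are always $\mathbb S_p$-modules. We say that $U$ is *finite on* a subgroup if its restriction to that subgroup is finite.

### 2.1 Finite representations

For $V\in\mathrm{Fun}(BP,\mathrm{Mod}(\math{\mathbb S}_p))$, let $V^h$ be the associated Borel complete genuine $P$-spectrum. Put $V^{\tau Q}=\Phi^QV^h$, with its Weyl group action. This construction is lax symmetric monoidal, and $V^{\tau C_p}$ is the Tate construction $V^{tC_p}$. If $W$ is a complex representation with $W^P=0$ and $W^Q\ne0$ for all proper $Q$, then
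$$V^{\tau P}=\operatorname{colim}_n\,(V\otimes S^{nW})^{hP}.\tag{2.1}$$
By default, $W$ is the reduced regular representation. For $Q$ normal in $P$, Borel completion of $\Phi^QV^h$ gives a monoidal natural transformation
$$V^{\tau P}\to (V^{\tau Q})^{\tau P/Q}.\tag{2.2}$$

**Proposition 2.1.** *Let $U\in\mathrm{Rep}(P)$ be finite.*

1. *For $Q$ normal in $P$, the representation $U^{\tau Q}$ of $P/Q$ is finite, and (2.2) is an equivalence for $U$.*
2. *The map $U^{\tau P}\otimes V^{\tau P}\to(U\otimes V)^{\tau P}$ is an equivalence for all $V$. In particular $(U^\vee)^{\tau P}$ is dual to $U^{\tau P}$.*
3. *If $U^{\tau Q}=0$ for all $Q$ outside a family $\mathcal F$, then $U$ lies in the thick subcategory generated by the $\mathbb S_p[P/Q]$ with $Q\in\mathcal F$.*

*Proof.* By Theorem 1.1, $U^h$ is compact. Hence $\Phi^QU^h$ is compact and Borel complete, which gives 1. Item 2 can be checked on orbits. For 3, the compact object $U^h$ is equivalent to its tensor product with the universal $\mathcal F$-space, so it is a retract of its tensor product with a finite subcomplex. ∎

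If $P$ is a Sylow subgroup of $G$, every $U\in\mathrm{Rep}(G)$ is a retract of $\mathrm{Ind}_P^GU$. So $U$ is finite if and only if it is finite on $P$. For the same reason, item 3 holds for $G$ and families of $p$-subgroups.

We call $U$ *$G$-perfect* if it is a perfect $\mathbb S_p[G]$-module. This can be tested after tensoring with $\mathbb F_p$. By Chouinard's theorem [Cho76], it holds if and only if $\pi_*(U\otimes\mathbb F_p)^{hE}$ is finite dimensional for all elementary abelian $p$-subgroups $E\subset G$.

### 2.2 $p$-adic spheres

The homotopy groups of $BSL_1(\mathbb S_p)$ are finite $p$-groups, so $[BG,BSL_1(\mathbb S_p)]$ is an abelian pro-$p$ group. The $J$-homomorphism $V\mapsto\mathbb S_p\otimes S^{V-2\dim_{\mathbb C}V}$ on the complex representation ring $RU(G)$ therefore extends continuously to $RU(G)\otimes\mathbb Z_p$.

We obtain invertible objects $J(\alpha)\in\mathrm{Rep}(G)$. They are compatible with restriction and satisfy $J(\alpha+\alpha')\simeq J(\alpha)\otimes J(\alpha')$. The action on $\mathbb F_p\otimes J(\alpha)\simeq\mathbb F_p$ is trivial.

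### 2.3 Carlsson's filtration

A map of $\mathcal A$-modules is an *Ext-equivalence* if it induces an isomorphism on $\mathrm{Ext}_{\mathcal A}^{*,*}(-,\mathbb F_p)$.

**Lemma 2.2.** *Let $(Y_n)$ be a tower of bounded below $\mathbb S_p$-modules with finitely generated homotopy groups. Suppose that $L=\operatorname{colim}H^*(Y_n)$ admits an Ext-equivalence to a finite $\mathcal A$-module $V$. Then $\lim Y_n$ is perfect, and its cohomology is isomorphic to $V$ as a graded vector space.*

*Proof.* There is a strongly convergent spectral sequence $\mathrm{Ext}^{s,t}_{\mathcal A}(L,\mathbb F_p)\Rightarrow\pi_{t-s}\lim Y_n$, obtained as the limit of Adams spectral sequences [CMP87]. This settles the case $V=0$.

Otherwise let $d$ be the lowest degree of $V$, and choose a surjection $V\to\Sigma^d\mathbb F_p$. The $E_2$-term vanishes for $t-s<d$, so the nonzero map $L\to\Sigma^d\mathbb F_p$ is realised by a map $\Sigma^d\mathbb S_p\to\lim Y_n$. This map is injective on homology, since it is detected in some $Y_n$. The tower of cofibres has cohomology $\ker(L\to\Sigma^d\mathbb F_p)$, which maps to $\ker(V\to\Sigma^d\mathbb F_p)$ by an Ext-equivalence. We conclude by induction on $\dim V$. ∎

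For $E\neq1$ and $Y\in\mathrm{Rep}(E)$, put
$$\Theta_E(Y)=\Sigma\lim_n\,(Y\otimes S^{-nW})_{hE},\qquad L(Y)=\operatorname{colim}_nH^*\big((Y\otimes S^{-nW})_{hE}\big).$$
Thus $L(Y)=\pi_{-*}(Y^\vee\otimes\mathbb F_p)^{\tau E}$ is $H^*(Y_{hE})$ with the Euler class of $W$ inverted. For $E=C_p$ we have $\Theta_E(Y)=Y^{tC_p}$.

The next proposition is the inductive step of [Car84], with coefficients.

**Proposition 2.3.** *Let $P\ne1$, and let $U\in\mathrm{Rep}(P)$ be finite on all proper subgroups.*

1. *If $F$ is the Frattini subgroup, then $U^{\tau P}\to(U^{\tau F})^{\tau P/F}$ is an equivalence.*
2. *If $P=E$ has rank $r$, there is a filtration $0=X_{r+1}\to X_r\to\dots\to X_1=U^{\tau E}$ with*
$$X_j/X_{j+1}\simeq\bigoplus_{[E:Q]=p^j}\Theta_{E/Q}(U^{\tau Q}).$$
*For $Q'\subsetneq E$, the map $U^{\tau E}\to(U^{\tau Q'})^{\tau E/Q'}$ is filtered. On layers it is the projection to the summands with $Q\supset Q'$.*

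*Proof.* For a genuine $P$-spectrum $Z$, put $\Theta(Z)=\Sigma\lim_n(Z\otimes S^{-nW})^P$. The cofibre sequence $S(\infty W)_+\to S^0\to S^{\infty W}$ gives a natural map
$$\Phi^PZ\to\Theta(S(\infty W)_+\otimes Z),$$
which is an equivalence if $\Theta(Z)=0$. This applies to $Z=U^h$.

Filter $S(\infty W)$, the universal space for proper subgroups, by the order of the isotropy. A proper subgroup $Q$ with normaliser $N$ contributes the layer
$$\Sigma\lim_n\,(U^{\tau Q}\otimes S^{-nW^Q})_{hN/Q}.$$
If $Q$ is not normal, then $W^Q$ has a trivial summand, so its Euler class vanishes. If $Q$ is normal and $P/Q$ is not elementary abelian, the Euler class vanishes on all elementary abelian subgroups, so it is nilpotent [Qui71]. In both cases the layer vanishes by Lemma 2.2, because $U^{\tau Q}$ is perfect. So only the subgroups $Q\supset F$ contribute, and their layers are $\Theta_{P/Q}(U^{\tau Q})$.

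Now let $Q'$ be a proper normal subgroup. Let $Z'$ be the genuine $P$-spectrum concentrated on the subgroups containing $Q'$ with $\Phi^{Q'}Z'=(U^{\tau Q'})^h$. Then $\Theta(Z')=0$, and $U^h\to Z'$ induces (2.2) on $\Phi^P$. By Proposition 2.1, it is an equivalence on $\Phi^Q$ for $Q'\subset Q\subsetneq P$. Comparing layers proves both items. ∎

## 3 Steenrod Modules

In this section $E$ has rank $r\ge1$. Let $\epsilon_1,\dots,\epsilon_r$ be a basis of $H^1(BE)$, let $t_j=\beta\epsilon_j$, and let $S=\mathbb F_p[t_1,\dots,t_r]$. For each subgroup $Q$ of index $p$, choose a character $\lambda_Q$ with kernel $Q$, and let $\chi_Q\in S$ be its Chern class. Put $e=\prod_Q\chi_Q$, a product of $\nu=(p^r-1)/(p-1)$ linear forms.

### 3.1 Invariants

A *flag* is a possibly empty chain $\sigma=(Q_1\subsetneq\dots\subsetneq Q_l)$ of proper nontrivial subgroups of $E$. Put
$$T_\sigma V=\big(\cdots(V^{\tau Q_1})^{\tau Q_2/Q_1}\cdots\big)^{\tau E/Q_l},\qquad R_\sigma=\pi_{-*}T_\sigma\mathbb F_p .$$
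The maps (2.2) give compatible transformations $T_\sigma\to T_{\sigma'}$ for $\sigma\subset\sigma'$. We abbreviate $R=R_\emptyset=H^*(BE)[e^{-1}]$.

We have $R_\sigma=H^*(BE)\otimes_SS_\sigma$, where $S_\sigma$ is built from $\mathbb F_p$ as follows: for each subquotient of the flag in turn, adjoin its Chern classes as graded power series variables and invert its nonzero linear forms. Thus $S_\emptyset=S[e^{-1}]$. Each $S_\sigma$ is flat over $S_\emptyset$. It is free over its subring $S_\sigma^{p^n}$ of $p^n$-th powers, with basis the monomials $t^\gamma$ with $0\le\gamma_j<p^n$. It embeds in an iterated Laurent series field over $\mathbb F_p$, so $\bigcap_nS_\sigma^{p^n}=\mathbb F_p$.

For $U\in\mathrm{Rep}(E)$, the representation $U^\vee\otimes\mathbb F_p$ is a finite extension of shifts of the trivial one. Hence there are natural $\mathcal A$-linear isomorphisms
$$L(U)\otimes_RR_\sigma\cong\pi_{-*}T_\sigma(U^\vee\otimes\mathbb F_p).\tag{3.1}$$

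Let $\zeta_i$ denote the element $\xi_i$ of the dual Steenrod algebra $\mathcal A_*$ if $p$ is odd, and $\xi_i^2$ if $p=2$. For $n\ge0$, let $\mathcal B_n\subset\mathcal A$ be dual to $\mathcal A_*/(\zeta_1^{p^n},\zeta_2^{p^n},\dots)$. These are normal Hopf subalgebras with union $\mathcal A$. The quotient $\mathcal A/\!/\mathcal B_n$ is concentrated in degrees divisible by $2p^n$, and $\mathcal B_n$ acts trivially on $S_\sigma^{p^n}$.

Given a character $\lambda$ with nonzero Chern class $\chi$, let $u_a$ denote the degree zero Thom class of $J(a\lambda)$, for $a\in\mathbb Z_p$. For an integer $a$, Steenrod operations act on $u_a$ as they do on $\chi^a$. By continuity,
$$\chi^mu_a\text{ is }\mathcal B_n\text{-invariant if }m\equiv-a \bmod p^n.\tag{3.2}$$
Changing $a$ by an integer changes $R_\sigma u_a$ only by a shift.

**Lemma 3.1.** *For a finite $\mathcal A$-module $V$, we have*
$$(V\otimes R_\sigma)^{\mathcal B_n}=V^{\mathcal B_n}\otimes S_\sigma^{p^n}\qquad\text{and}\qquad(V\otimes R_\sigma)^{\mathcal A}=V^{\mathcal A}.$$

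*Proof.* For large $i$, the $i$-th Milnor primitive and the Milnor basis elements dual to powers of $\zeta_i$ act on $V\otimes R_\sigma$ through the second factor alone.

The $i$-th primitive acts as $\sum_jt_j^{p^i}\partial/\partial\epsilon_j$. For $r$ consecutive values of $i$, the Moore determinant $\det(t_j^{p^i})$ is a unit. So a $\mathcal B_0$-invariant lies in $V\otimes S_\sigma$.

For $m<n$, the element dual to $\zeta_i^{p^m}$ lies in $\mathcal B_n$ and sends $f^{p^m}$ to $(\sum_jt_j^{p^i}\partial f/\partial t_j)^{p^m}$. By induction on $m$, a $\mathcal B_n$-invariant lies in $V\otimes S_\sigma^{p^n}$. Both formulas follow. ∎

A *Steenrod module* is a finitely generated graded $S_\emptyset$-module with an $\mathcal A$-action satisfying the Cartan formula. Steenrod modules *over $R$* are defined likewise. A Steenrod module over $R$ is *unipotent*, with *degrees* $d_1,\dots,d_\rho$, if it has a filtration with quotients $\Sigma^{d_1}R,\dots,\Sigma^{d_\rho}R$.

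**Lemma 3.2.** *Let $L\neq0$ be a Steenrod module.*

1. *$L$ is torsion-free over $S_\emptyset$ and has finite length as a Steenrod module.*
2. *There are a homogeneous $0\ne x\in L$ and $a\in\mathbb Z_p$ with the following property. If $L_n$ is the span of the $\mathcal B_n$-invariants of degree congruent to $|x|-2a$ modulo $2p^n$, then $x\in S_\emptyset L_n$ for all $n$.*
3. *The Steenrod modules $Ru_a$ over $R$ are simple.*

*Proof.* 1. The torsion submodule is $\mathcal A$-stable, because $\mathcal B_n$ commutes with $p^n$-th powers. Its annihilator is then a nonzero $\mathcal A$-stable homogeneous ideal. By Serre's theorem [Ser65], such an ideal contains a product of nonzero linear forms, so the torsion submodule vanishes. Applying this to quotients shows that the length is at most the rank.

2. The algebra $\mathcal B_n$ is an increasing union of finite dimensional graded subalgebras. Each has nonzero invariants in $L$, and these invariants form a saturated $S_\emptyset^{p^n}$-submodule. A decreasing chain of such submodules stabilises, so $L^{\mathcal B_n}\neq0$.

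By compactness there is $\delta\in\lim_n\mathbb Z/2p^n$ such that, for every $n$, the part $L_n$ of $L^{\mathcal B_n}$ in degrees congruent to $\delta$ is nonzero. It is $\mathcal A$-stable, since $\mathcal A$ acts on $L^{\mathcal B_n}$ through $\mathcal A/\!/\mathcal B_n$. The nonzero Steenrod submodules $S_\emptyset L_n$ decrease, so they stabilise. Take $x\neq 0$ in their intersection and define $a$ by $\delta=|x|-2a$.

3. A nonzero submodule contains a nonzero $\mathcal B_0$-invariant, which lies in $S_\emptyset u_a$ by Lemma 3.1. The quotient is then torsion, hence zero. ∎

### 3.2 Weights

**Proposition 3.3.** *Let $Y\in\mathrm{Rep}(E)$. Suppose that $L(Y)$ has a filtration whose quotients are $\Sigma^{d_1}R,\dots,\Sigma^{d_\rho}R$, together with, if $r=1$, some shifts of modules $Ru_a$ with $a\notin\mathbb Z$. Then $\Theta_E(Y)$ is perfect. Its homology has a basis consisting of $p^{r(r-1)/2}$ elements of degree $d_i+1-r$ for each $i$.*

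*Proof.* By [AGM85, Thm. 1.1], the map $R\to\mathbb F_p\otimes_{\mathcal A}R$ is an Ext-equivalence, and its target has dimension $p^{r(r-1)/2}$ and lies in degree $-r$.

Next let $r=1$ and $a\notin\mathbb Z$. We claim that $Ru_a\to0$ is an Ext-equivalence. Let $\mathcal A(n)\subset\mathcal B_n$ be the usual finite subalgebra. It is generated by $\beta$ and the $P^i$ with $i<p^n$, or by the $Sq^i$ with $i<2^{n+1}$ if $p=2$. The calculation underlying the theorems of Lin and Gunawardena ([LDMA80], [AGM85, §2]) gives
$$\mathrm{Tor}^{\mathcal A(n)}(\mathbb F_p,R)\cong\bigoplus_{j\in p^n\mathbb Z}\Sigma^{2j-1}\,\mathrm{Tor}^{\mathcal A(n-1)}(\mathbb F_p,\mathbb F_p).$$
Here multiplication by $t_1^{p^n}$ shifts $j$ by $p^n$. Passage from $n$ to $n+1$ maps the $j$-th summand into the $j$-th summand if $p^{n+1}\mid j$, and kills it otherwise.

By (3.2), $Ru_a$ is a shift of $R$ as an $\mathcal A(n)$-module. So $\mathrm{Tor}^{\mathcal A(n)}(\mathbb F_p,Ru_a)$ has the same description, with summands indexed by the integers $j\equiv-a \bmod p^n$. No integer satisfies all these congruences, so every summand dies in the colimit. Hence $\mathrm{Tor}^{\mathcal A}(\mathbb F_p,Ru_a)=0$, and the claim follows by duality.

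Finally, consider an extension $0\to L'\to L\to L''\to0$, and Ext-equivalences $L'\to V'$ and $L''\to V''$ to finite modules. Then $\mathrm{Ext}^1(V'',V')\cong\mathrm{Ext}^1(L'',V')$. So $L$ maps by an Ext-equivalence to an extension of $V''$ by $V'$. Now apply Lemma 2.2. ∎

Let $\lambda$ be a faithful character of $C_p$. For $Y\in\mathrm{Rep}(C_p)$ and $a\in\mathbb Z_p$, put
$$\Psi_a(Y)=(Y\otimes J(-a\lambda))^{tC_p}.$$
The *weights* of $Y$ are the classes $a\in\mathbb Z_p/\mathbb Z$ with $\Psi_a(Y)\neq0$. Sums over $a$ below run over representatives of $\mathbb Z_p/\mathbb Z$.

**Proposition 3.4.** *Let $Y\in\mathrm{Rep}(C_p)$.*

1. *The composition factors of $L(Y)$ over $R$ are shifts of modules $Ru_a$. Each $\Psi_a(Y)$ is perfect, and its total Betti number is the number of factors that are shifts of $Ru_a$.*
2. *We have $L(Y)\cong\bigoplus_aH^*(\Psi_aY)\otimes Ru_a$. Moreover, the natural map*
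$$\bigoplus_a\Psi_a(Y)\otimes(J(a\lambda)\otimes\mathbb F_p)^{tC_p}\to(Y\otimes\mathbb F_p)^{tC_p}$$
*is an equivalence.*

*Proof.* Let $L\ne0$ be a Steenrod module over $R$, and take $x$ and $a$ as in Lemma 3.2. Since $S_\emptyset=\mathbb F_p[t_1^{\pm1}]$, comparing degrees shows that $t_1^mx\in L_n$ whenever $m\equiv-a\bmod p^n$. By (3.2), the map $u_a\mapsto x$ is $\mathcal B_n$-linear for every $n$. It therefore embeds the simple module $\Sigma^{|x|}Ru_a$ in $L$. Item 1 follows by induction and Proposition 3.3.

In particular $\Psi_a(J(a'\lambda))=0$ unless $a-a'\in\mathbb Z$, while $\Psi_a(J(a\lambda))=\mathbb S_p$. Since the $\Psi_a(Y)$ are perfect and almost all zero, (2.1) provides, for large $n$, a map
$$\bigoplus_a\Psi_a(Y)\otimes J(a\lambda)\otimes S^{-n\lambda}\to Y$$
that induces an equivalence on every $\Psi_a$. By item 1, its cofibre has vanishing Tate cohomology. This gives item 2. ∎

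### 3.3 A unipotence theorem

**Theorem 3.5.** *Let $r\geq2$, and let $L$ be a Steenrod module over $R$. Suppose that for each $Q$ of index $p$ there is an isomorphism*
$$L\otimes_RR_{(Q)}\cong\bigoplus_aV_{Q,a}\otimes R_{(Q)}u_a,$$
*linear over $R_{(Q)}$ and $\mathcal A$. Here the $V_{Q,a}$ are finite $\mathcal A$-modules, almost all zero, and $u_a$ is formed using $\lambda_Q$. If $r\geq3$, suppose also that $V_{Q,a}=0$ for $a\notin\mathbb Z$.*

*Then $V_{Q,a}=0$ for $a\notin\mathbb Z$ in all cases. Moreover $L$ is unipotent, and its degrees are those of a homogeneous basis of any $V_{Q,0}$.*

*Proof.* We may assume $L\neq0$. Take $x$, $a$ and $L_n$ as in Lemma 3.2, and put $d=|x|$. We will construct a nonzero $\mathcal A$-invariant element of $L$.

*Step 1: local invariants.* Fix $Q$ and take $a$ as the representative of its class. Let $Z_Q$ be the space of elements $v\otimes u_a$ with $v\in V_{Q,a}^{\mathcal A}$ of degree $d$.

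By Lemma 3.1 and (3.2), for large $n$ the $\mathcal B_n$-invariants of $L\otimes_RR_{(Q)}$ have a basis over $S_{(Q)}^{p^n}$ consisting of elements $v\otimes\chi_Q^{m'}u_{a'}$. Here $v$ is $\mathcal A$-invariant and $m'\equiv-a'\bmod p^n$. Such an element has degree congruent to $|v|-2a'$ modulo $2p^n$. For large $n$, this agrees with $d-2a$ only if $a'=a$ and $|v|=d$. Therefore
$$L_n\subset S_{(Q)}^{p^n}\,\chi_Q^m\,Z_Q\qquad(n\gg0,\ m\equiv-a\bmod p^n).\tag{3.3}$$
We use here that $L$ embeds in $L\otimes_RR_{(Q)}$, being torsion-free. It follows that $x\in S_{(Q)}Z_Q$. In particular $V_{Q,a}\neq0$, so $a\in\mathbb Z$ if $r\ge3$.

*Step 2: a finite set.* The ring $S_{(Q)}$ consists of graded Laurent series in $\chi_Q$. Let $O_Q$ be its subring of power series. The element $e/\chi_Q$ is a unit of $O_Q$, and the monomials $t^\gamma$ with $0\le\gamma_j<p^n$ form a basis of $O_Q$ over $O_Q^{p^n}$. Put
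$$N=\{y\in L:\ y\in O_QZ_Q\text{ for all }Q\}.$$
Choose an integer $C$ with $e^Cx\in N$.

Embed $L$ in a finitely generated graded free $S_\emptyset$-module. The coordinates of the elements of $N$ have uniformly bounded pole order along each $\chi_Q$. So they lie in $e^{-C'}S$ for some $C'$. Hence $N$ has only finitely many homogeneous elements of degree at most $|e^Cx|$.

*Step 3: descent along Frobenius.* Let $n$ be large and $m\equiv-a\bmod p^n$. Since $x\in S_\emptyset L_n$, we can write
$$e^{m+C}x=\sum_{0\le\gamma_j<p^n}t^\gamma x_\gamma$$
with $x_\gamma\in L_n$ and all terms homogeneous of the same degree.

The left side lies in $\chi_Q^mO_QZ_Q$. Use (3.3) and compare coefficients of the $t^\gamma$ to obtain $x_\gamma\in\chi_Q^mO_Q^{p^n}Z_Q$. This holds for every $Q$. So, for any nonzero $x_\gamma$, the element $e^{-m}x_\gamma$ lies in $N$ and has degree at most $|e^Cx|$.

By Step 2, a single homogeneous $y\ne0$ arises in this way for infinitely many $n$. For these $n$ we have $e^my\in L_n$ whenever $m\equiv-a\bmod p^n$. Comparing degrees gives
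$$|y|-2\nu a=d-2a\quad\text{in }\lim_n\mathbb Z/2p^n.$$
Thus $(\nu-1)a\in\mathbb Z$. If $r=2$, then $\nu-1=p$, and so $a\in\mathbb Z$ in this case too. The element $z=e^{-a}y$ is now $\mathcal B_n$-invariant for infinitely many $n$, hence $\mathcal A$-invariant.

*Step 4: induction.* By Lemma 3.2, $Rz\cong\Sigma^{|z|}R$. The degree congruences of Step 1 show that $V_{Q,a'}\otimes R_{(Q)}u_{a'}$ has no nonzero $\mathcal A$-invariants if $a'\notin\mathbb Z$. By Lemma 3.1, $z$ therefore corresponds to a nonzero element of $V_{Q,0}^{\mathcal A}$. So $L/Rz$ satisfies the hypotheses, with $V_{Q,0}$ replaced by $V_{Q,0}/\mathbb F_pz$. Induction on the length of $L$ completes the proof. ∎

## 4 Detection on Cyclic Subgroups

We now prove the inductive form of Theorem 1.2.

**Theorem 4.1.** *Let $P\ne1$, and let $U\in\mathrm{Rep}(P)$ be finite on all proper subgroups.*

1. *If $P$ is not cyclic, then $U$ is finite.*
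2. *If $P$ is cyclic with maximal subgroup $P'$, then $U$ is finite if and only if $U^{\tau P'}\in\mathrm{Rep}(C_p)$ has no nonzero weight.*

Call $U$ *admissible* if it is finite on all proper subgroups and, when $P$ is cyclic, satisfies the condition on weights. The admissible representations form a thick subcategory that contains the finite ones. We must show that the two subcategories agree.

**Lemma 4.2.** *Suppose that Theorem 4.1 holds for groups of order less than $|E|$, and let $U\in\mathrm{Rep}(E)$ be admissible. Then $U^{\tau E}$ is perfect, and it vanishes if and only if $L(U)=0$.*

*Proof.* Let $r$ be the rank of $E$. For $r=1$ this is Proposition 3.4, so let $r\ge2$.

For $Q$ of index $p$, formula (3.1) and Propositions 2.1 and 3.4 give
$$L(U)\otimes_RR_{(Q)}\cong\pi_{-*}\big((U^{\tau Q})^\vee\otimes\mathbb F_p^{\tau Q}\big)^{tC_p}\cong\bigoplus_aH^*(\Psi_aU^{\tau Q})\otimes R_{(Q)}u_a.$$

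If $r\geq3$, then $U^{\tau Q}$ is a finite representation of $E/Q$ for all $1\neq Q\neq E$. For index at least $p^2$ this is the inductive hypothesis, and the case of index $p$ then follows from Proposition 2.1. Consequently all maps $T_\sigma U\to T_{\sigma'}U$ between nonempty flags are equivalences. By (3.1) and Proposition 2.1, we also have isomorphisms
$$L(U)\otimes_RR_\sigma\cong H^*(T_\sigma U)\otimes R_\sigma,\tag{4.1}$$
natural in the nonempty flag $\sigma$.

So Theorem 3.5 applies for every $r\geq 2$, and $L(U)$ is unipotent, say with degrees $d_1,\dots,d_\rho$. Each $L(U^{\tau Q})$ with $Q\neq E$ is unipotent with the same degrees. For $Q$ of index $p$ this follows from Theorem 3.5 and Proposition 3.4. For the other nontrivial $Q$, it is the base change of $H^*(T_{(Q)}U)$, and $T_{(Q)}U\simeq T_{(Q_1)}U$ for any $Q_1\supset Q$ of index $p$.

By Proposition 3.3, the layers $X_j/X_{j+1}$ of Proposition 2.3 are perfect, and they vanish if $\rho=0$. It remains to show that $X_1=U^{\tau E}$ is nonzero when $\rho>0$.

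*The case $r=2$.* The total Betti number of $X_1/X_2$ is $(p+1)\rho$, while that of $X_2$ is $p\rho$. So $X_1\neq0$.

*The case $r\geq3$.* Choose a unipotent filtration of $L(U)$, with invariant generators $z_1,\dots,z_\rho$ of its quotients. By Lemma 3.1, the isomorphism (4.1) carries $z_1$ into $H^*(T_\sigma U)$. Pass to the quotient and repeat. We obtain a filtration of $H^*(T_\sigma U)$ with one-dimensional quotients generated by the $z_i$, natural in $\sigma$.

Let $d$ be the largest of the $d_i$, and let $i$ be the last index with $d_i=d$. The coefficient of $z_i$ is a nonzero functional on $H^d(T_\sigma U)$. Thus there are nonzero classes $y_\sigma\in H_d(T_\sigma U)$, compatible with refinement of flags.

By Proposition 3.3, $X_j/X_{j+1}$ has homology only in degrees at most $d+1-j$. Hence $H_{d-1}(X_3)=0$, and the sequence
$$H_d(X_1)\to\bigoplus_{[E:Q]=p}H_d(T_{(Q)}U)\xrightarrow{\ \partial\ }\bigoplus_{[E:Q']=p^2}H_{d-1}\big(\Theta_{E/Q'}(U^{\tau Q'})\big)$$
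is exact.

By Proposition 2.3, the $Q'$-component of $\partial$ is the corresponding boundary map for the representation $U^{\tau Q'}$ of $E/Q'$. It kills the family $(y_{(Q)})_{Q\supset Q'}$, because that family is the image of $y_{(Q')}\in H_d\big((U^{\tau Q'})^{\tau E/Q'}\big)$. So $(y_{(Q)})_Q$ is a nonzero element of $\ker\partial$, and $H_d(X_1)\neq0$. ∎

*Proof of Theorem 4.1.* We induct on $|P|$. Let $F$ be the Frattini subgroup, and let $U$ be admissible. Then $U^{\tau F}$ is an admissible representation of $P/F$. By Proposition 2.3 and Lemma 4.2, $U^{\tau P}$ is perfect, and it vanishes exactly when $L(U^{\tau F})=0$.

Since $U^{\tau P}$ is perfect, (2.1) gives a map $U^{\tau P}\otimes S^{-nW}\to U$ that induces an equivalence on $(-)^{\tau P}$. Its source is finite. Replacing $U$ by the cofibre, we may assume $U^{\tau P}=0$, and hence $L(U^{\tau F})=0$.

By Proposition 2.1, $L((U\otimes U^\vee)^{\tau F})$ also vanishes. So $U\otimes U^\vee$ is admissible and $(U\otimes U^\vee)^{\tau P}=0$. By (2.1), the map $U\to U\otimes S^{nW}$ is null for some $n$.

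Therefore $U$ is a retract of $U\otimes S(nW)_+$. The latter is built from finitely many shifts of representations $\mathrm{Ind}_Q^PU$ with $Q$ proper, and these are finite. ∎

*Proof of Theorem 1.2.* Pass to a Sylow subgroup and apply Theorem 4.1 inductively to its subgroups. This proves the first assertion.

For the second, let $C\subset G$ be a nontrivial cyclic $p$-subgroup with maximal subgroup $C'$, and put
$$\omega_C=\mathrm{Ind}_C^G(\mathbb C[C/C']-p)\in RU(G).$$
Its character is supported on the conjugates of the generators of $C$. So $J(x\omega_C)$, for $x\in\mathbb Z_p$, is trivial on every subgroup that contains no conjugate of $C$.

The restriction of $\omega_C$ to $C$ is $[N_G(C):C]\,(\mathbb C[C/C']-p)$, which is inflated from $C/C'$. The Thom classes of all faithful characters of $C_p$ have the same Steenrod operations. Hence
$$J(x\omega_C)^{\tau C'}\text{ has the single weight }(p-1)[N_G(C):C]\,x.\tag{4.2}$$
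For irrational $x$, the representation $J(x\omega_C)$ is therefore not finite, although it is finite on every member of any family that omits $C$. ∎

Write $\mathrm{Sp}^{P,\omega}_p$ for the $\infty$-category of compact genuine $P$-spectra over $\mathbb S_p$.

**Corollary 4.3.** *Restriction induces an equivalence*
$$\mathrm{Sp}_p^{P,\omega}\simeq\lim_{P/C}\ \mathrm{Sp}_p^{C,\omega},$$
*where the limit is taken over the orbits with cyclic isotropy.*

*Proof.* The colimit of the spaces $BC$ over these orbits is $BP$, so $\mathrm{Rep}(P)\simeq\lim\mathrm{Rep}(C)$. By Theorem 1.1, both sides of the asserted equivalence are full subcategories of $\mathrm{Rep}(P)$. They agree by Theorem 1.2. ∎

## 5 Spherical Equivalences and Splendid Equivalences

In this section $k$ is a finite field of characteristic $p$, and $\Lambda$ is the finite étale $\mathbb S_p$-algebra with $\pi_0\Lambda=W(k)$. Representations, duals and mapping spectra are now $\Lambda$-linear. Every representation $U$ is a retract of $\Lambda\otimes_{\mathbb S_p}U$, so finiteness over $\Lambda$ and over $\mathbb S_p$ agree. Thus the preceding results apply.

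Fix block idempotents $b\in kG$ and $c\in kH$. They lift uniquely to central idempotents over $W(k)$, and so cut out factors $\Lambda[G]b$ and $\Lambda[H]c$. A *spherical equivalence* is an invertible bimodule $M$ between these algebras, or equivalently a $\Lambda$-linear equivalence of their module categories. We view $M$ as a representation of $G\times H$. It is both $G$-perfect and $H$-perfect, and its inverse is $M^\vee$.

For $\alpha\in RU(H)\otimes\mathbb Z_p$, tensoring with $J(\alpha)$ is an autoequivalence of $\Lambda[H]$-modules that reduces to the identity over $k$. It therefore preserves blocks. So $M\otimes J(\alpha)$ is again a spherical equivalence, with the same reduction $k\otimes_\Lambda M$.

Following [Ric96], in the form used in [BM23], a *splendid Rickard complex* is a bounded complex $X$ of $(kGb,kHc)$-bimodules with two properties. Its terms are summands of permutation bimodules on finite bisets that are free on both sides. There are chain homotopy equivalences $X\otimes_{kH}X^\vee\simeq kGb$ and $X^\vee\otimes_{kG}X\simeq kHc$.

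The block $c$ has *principal type* if its Brauer image $\mathrm{Br}_Q(c)\in kC_H(Q)$ is zero or a block for every $p$-subgroup $Q$. We refer to [Lin18] for the standard block theory used below.

**Lemma 5.1.** *Let $U$ be a finite representation of a finite group $\Gamma$, and suppose that $U$ is $K$-perfect for a normal subgroup $K$. Then $U^{\tau Q}=0$ for every $p$-subgroup $Q$ with $Q\cap K\ne1$.*

*Proof.* We have $U^{\tau(Q\cap K)}=0$. Apply Proposition 2.1 to the normal subgroup $Q\cap K$ of $Q$. ∎

**Lemma 5.2.** *If $Y$ is an $E$-perfect representation of $E\times C_p$, then each $\Psi_a(Y)$ is $E$-perfect.*

*Proof.* Let $t$ and $s_1,\dots,s_r$ be the Chern classes of $C_p$ and of $E$. Since $Y$ is $E$-perfect, $N=\pi_*(Y\otimes\mathbb F_p)^{h(E\times C_p)}$ is finitely generated over $\mathbb F_p[t]$. So each $s_i/t$ satisfies a nonzero polynomial equation over $\mathbb F_p$ on $N[t^{-1}]$. As in (3.1),
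$$\pi_*\big((Y\otimes\mathbb F_p)^{tC_p}\big)^{hE}\cong N\otimes_{\mathbb F_p[t,s_1,\dots,s_r]}\mathbb F_p[t^{\pm1}][[s_1,\dots,s_r]].$$
In the power series ring, a nonzero polynomial in $s_i/t$ is a unit times a power of $s_i$. So the $s_i$ act nilpotently on this module.

By Proposition 3.4, it has $\pi_*(\Psi_a(Y)\otimes\mathbb F_p)^{hE}$ as an $H^*(BE)$-linear retract. That retract is finitely generated, hence finite dimensional. ∎

**Proposition 5.3.** *Let $c$ have principal type, and let $M$ be a spherical equivalence. Then $M\otimes J(\alpha)$ is finite for some $\alpha\in RU(H)\otimes\mathbb Z_p$.*

*Proof.* Suppose that $M$ is finite on all cyclic $p$-subgroups of $G\times H$ of order less than $p^m$. We will twist $M$ so that this also holds for order $p^m$. By induction and Theorem 1.2, this suffices.

A $G$-perfect representation is perfect on any cyclic $p$-subgroup that meets $G$ nontrivially. So we need only consider graphs $C_\phi$ of homomorphisms $\phi\colon C\to G$, where $C\subset H$ is cyclic of order $p^m$. Fix $C$, let $C'$ be its maximal subgroup, and let $\lambda$ be a character of $C$ with kernel $C'$. Put
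$$M_{\phi,a}=\Psi_a\big(M^{\tau C'_\phi}\big).$$
We claim that $M_{\phi,a}\ne0$ for at most one pair consisting of a conjugacy class of $\phi$ and a class $a\in\mathbb Z_p/\mathbb Z$.

*Step 1: $M_{\phi,a}$ is perfect over the centraliser $C_G(\phi)$.* Let $E\subset C_G(\phi)$ be elementary abelian. A cyclic subgroup of $E\times C'_\phi$ either meets $G$ or has order less than $p^m$. So $M$ is finite on $E\times C'_\phi$ by Theorem 1.2. By Lemma 5.1 and Proposition 2.1, it is built there from orbits on which $E$ acts freely. Hence $M^{\tau C'_\phi}$ is $E$-perfect, and so is $M_{\phi,a}$ by Lemma 5.2.

*Step 2: orthogonal objects.* Let $\mathcal T$ be the Verdier quotient of the representations of $G\times C$ by those induced from $G\times C'$. Its mapping spectra are
$$\{X,Y\}=\operatorname{colim}_n\mathrm{map}_{G\times C}(X\otimes S^{-n\lambda},Y)=\mathrm{map}_G(X,Y)^{\tau C}.$$
Put $F_{\phi,a}=\Lambda[(G\times C)/C_\phi]\otimes J(a\lambda)$. If $Y$ is finite on $C'_\phi$, Proposition 2.3 gives
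$$\{F_{\phi,a},Y\}\simeq\Psi_a\big(Y^{\tau C'_\phi}\big).$$
It follows that the $F_{\phi,a}$ for distinct classes of pairs are mutually orthogonal in $\mathcal T$, and that $\{F_{\phi,a},F_{\phi,a}\}\simeq\Lambda[C_G(\phi)]$.

*Step 3: decomposing $M$.* By Step 1, the object $D_{\phi,a}=M_{\phi,a}\otimes_{\Lambda[C_G(\phi)]}F_{\phi,a}$ lies in the thick subcategory generated by $F_{\phi,a}$. For large $n$, perfectness also gives a map
$$\bigoplus_{\phi,a}D_{\phi,a}\otimes S^{-n\lambda}\to M$$
that induces an equivalence on each $\{F_{\phi,a},-\}$.

Its cofibre $N$ is $G$-perfect and finite on cyclic $p$-subgroups of order less than $p^m$ in $G\times C$. Moreover, $N^{\tau C'_\phi}$ has no weights, for any $\phi$. By Theorems 4.1 and 1.2, $N$ is finite.

We have $N^{\tau C_\phi}=0$ for all $\phi$. Together with Lemma 5.1, this shows that $N^{\tau Q}=0$ for every $p$-subgroup $Q$ surjecting onto $C$. By Proposition 2.1, $N$ vanishes in $\mathcal T$. Thus $M\simeq\bigoplus D_{\phi,a}$ in $\mathcal T$, and
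$$\pi_0\{M,M\}\cong\prod_{\phi,a}\pi_0\{D_{\phi,a},D_{\phi,a}\}.$$
The factor indexed by $(\phi,a)$ is nonzero exactly when $M_{\phi,a}\neq0$.

*Step 4: using invertibility.* We have $\mathrm{map}_G(M,M)\simeq\mathrm{map}_H(\Lambda[H]c,\Lambda[H]c)$ as algebras with $C$-action. For the conjugation action, Theorem 1.1 gives $\Lambda[H]^{\tau C}\simeq\Lambda[C_H(C)]$. The induced map $\pi_0\Lambda[H]^{hC}\to kC_H(C)$ is the Brauer homomorphism applied to the underlying element of $(kH)^C$.

So, up to passing to the opposite ring, $\pi_0\{M,M\}$ is the factor of $W(k)[C_H(C)]$ that lifts $kC_H(C)\mathrm{Br}_C(c)$. By hypothesis this ring is zero or indecomposable. The claim follows.

*Step 5: twisting.* We have found $a_C\in\mathbb Z_p/\mathbb Z$ such that every weight of every $M^{\tau C'_\phi}$ equals $a_C$. The group $\mathbb Z_p/\mathbb Z$ is divisible, so there is $x_C\in\mathbb Z_p$ with
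$$(p-1)[N_H(C):C]\,x_C\equiv-a_C \bmod \mathbb Z.$$
Twist $M$ by $J(\sum_Cx_C\,\omega_C)$, where $C$ runs over the conjugacy classes of cyclic subgroups of $H$ of order $p^m$. This changes nothing on smaller cyclic subgroups. By (4.2), it makes all the weights zero. By Theorem 4.1, the twisted bimodule is finite on each $C_\phi$. ∎

We can now prove Theorem 1.3, in a slightly more general form.

**Theorem 5.4.** *Suppose that $c$ has principal type or a normal defect group. For every spherical equivalence $M$ between $b$ and $c$, the reduction $k\otimes_\Lambda M$ is isomorphic in the derived category to a splendid Rickard complex.*

*Proof.* First let $c$ have principal type. This includes principal blocks, by Brauer's third main theorem. By Proposition 5.3 we may assume that $M$ is finite.

Let $\mathcal H(G,H)$ be the additive $\infty$-category of retracts of bimodules $\Lambda[T]$, with $T$ a finite biset that is free on both sides. Let $\mathcal P(G,H)$ be the thick subcategory that it generates. By Lemma 5.1 and Proposition 2.1, $M$ lies in $\mathcal P(G,H)$.

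By Theorem 1.1 and passage to Sylow subgroups, the mapping spectra of $\mathcal H(G,H)$ are connective. So $\mathcal H(G,H)$ is the heart of a bounded weight structure on $\mathcal P(G,H)$. Exact functors out of $\mathcal P(G,H)$ are therefore equivalent to additive functors out of $\mathcal H(G,H)$ [Sos19, §3]. In particular, $X\mapsto\pi_0(k\otimes_\Lambda X)$ extends to an exact functor $w$. It takes values in bounded complexes, up to chain homotopy, of summands of the bimodules $k[T]$.

The same universal property, applied in each variable, gives
$$w(X\otimes_{\Lambda[H]}Y)\simeq w(X)\otimes_{kH}w(Y),\qquad w(X^\vee)\simeq w(X)^\vee.$$
It also identifies the image of $w(X)$ in the derived category with $k\otimes_\Lambda X$.

The bimodules $\Lambda[G]b$ and $\Lambda[H]c$ lie in the respective hearts, and $w$ sends them to $kGb$ and $kHc$. So $w(M)\simeq b\,w(M)\,c$. Applying $w$ to $M\otimes_{\Lambda[H]}M^\vee\simeq\Lambda[G]b$ and $M^\vee\otimes_{\Lambda[G]}M\simeq\Lambda[H]c$ shows that $b\,w(M)\,c$ is a splendid Rickard complex.

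Now let $c$ have a normal defect group $D$. Choose a maximal Brauer pair $(D,f)$, with stabiliser $H_0$. Then $f$ is a block of $kH_0$ whose only maximal Brauer pair is $(D,f)$, so it has principal type. The bimodule $kHf$ is a splendid Morita equivalence between $c$ and $f$. Its lift $\Lambda[H]f$ is invertible by Nakayama's lemma. Apply the first case to $M\otimes_{\Lambda[H]}\Lambda[H]f$, and compose the resulting complex with $fkH$. ∎

**Remark 5.5.** The hypothesis on $c$ serves only to make the weights depend on $C$ alone, so that a virtual representation of $H$ can cancel them. We have not proved the theorem without it. It always holds in the situation of Broué's conjecture, where $c$ is a block of $N_G(D)$ with defect group $D$.
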